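\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ptwo}{p_{2\to2}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Press}{\operatorname{Pressure}}

\title[Percolation on a Hyperbolic Group]{Percolation on a Hyperbolic Group: Analyticity of the Dimension of the Limit Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60K35, secondary 20F67, 37D35, 28A78}
\keywords{percolation, hyperbolic group, limit set, Hausdorff dimension, Ancona inequality, critical exponent}

\begin{document}

\begin{abstract}
For Bernoulli bond percolation on a regular tessellation of the hyperbolic plane, the Hausdorff dimension of the limit set of an infinite cluster is shown to be real-analytic in $p$ throughout the coexistence phase. The dimension continues analytically through $p_c$, where it has a simple zero, and it tends to $1$ at the uniqueness threshold with critical exponent $2$. On an arbitrary Cayley graph of a nonelementary hyperbolic group, the dimension is identified and shown to be analytic from $p_c$ up to the $\ell^2$-boundedness threshold.
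\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limit sets and their dimension}
Let $\Gamma$ be a nonelementary word-hyperbolic group that acts on a connected, locally finite graph $G=(V,E)$, transitively on $V$ and with finite stabilizers. Every Cayley graph of $\Gamma$ is an example. In \emph{Bernoulli bond percolation} the edges of $G$ are independently open with probability $p$, and the \emph{clusters} are the components of the open subgraph. Infinite clusters appear at a threshold $p_c$, and there is only one above a threshold $p_u$. The \emph{connection function} is
\[
\tau_p(u,v)=P_p\{u\lr v\}.
\]
Write $T_p$ for the matrix with these entries, and $\ptwo$ for the supremum of those $p$ at which $T_p$ is bounded on $\ell^2(V)$. Hutchcroft \cite{H1} proved that
\begin{equation}\label{eq:thresholds}
p_c<\ptwo\le p_u .
\end{equation}
Thus there is a \emph{coexistence phase} $(p_c,p_u)$, with infinitely many infinite clusters. For planar graphs this phase had been found earlier by Lalley \cite{L1} and by Benjamini and Schramm \cite{BS}.

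The \emph{limit set} $\Lambda(K)$ of a cluster $K$ is the set of its accumulation points in the Gromov boundary $\partial\Gamma$. To measure it, let $X$ be either $G$ itself or a proper CAT$(-1)$ space on which $\Gamma$ acts properly and cocompactly by isometries. Fix base points $o\in V$ and $o_X\in X$, put $|g|_X=d_X(o_X,go_X)$, and give $\partial\Gamma=\partial X$ a visual metric with parameter $a>0$. If $X=\HH^2$, take the Euclidean metric on the circle, so that $a=1$. Define
\begin{equation}\label{eq:delta}
\delta(p)=\inf\Big\{s\in\mathbb R:\ \sum_{g\in\Gamma}\tau_p(o,go)\,e^{-s|g|_X}<\infty\Big\}.
\end{equation}

On a regular tree the dimension of $\Lambda(K)$ has a closed form \cite{Hawkes}. The basic result for one-ended graphs is due to Lalley \cite{L2}. For site percolation on certain planar Cayley graphs of cocompact Fuchsian groups he obtained a variational formula for the dimension, and deduced that it increases continuously and strictly from $0$ to $1$ across the coexistence phase. Hutchcroft and Pan \cite{HP} proved continuity up to $p_u$, followed by a jump, for the product of a tree with $\mathbb Z^d$. Sakamoto \cite{Sak} has recently proved continuity in $p$ of a different quantity, the dimension of harmonic measure on a cluster in a hyperbolic group.

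These results leave open whether the dimension has singularities inside the coexistence phase, how it behaves at the ends of that phase, and what it is when the hyperbolic graph is not planar. The first theorem applies to all hyperbolic groups.

\begin{theorem}\label{thm:general}
The function $\delta$ is real-analytic on $(0,\ptwo)$, with $\delta'>0$ and $\delta(p_c)=0$. For each $p\in(p_c,\ptwo)$, almost surely every infinite cluster $K$ satisfies
\begin{equation}\label{eq:dimension}
\dim_H\Lambda(K)=\delta(p)/a .
\end{equation}
\end{theorem}

In particular, just above $p_c$ the dimension is a convergent power series in $p-p_c$ with a positive linear term.

By a \emph{regular tessellation} we mean the graph $G$ formed by the vertices and sides of an edge-to-edge tiling of $X=\HH^2$ by congruent compact regular polygons, with $\Gamma$ its symmetry group. The standard Cayley graph of a surface group of genus at least $2$ is such a graph. Here $\ptwo<p_u$ (see \cite{H1,HP}), so the next theorem reaches beyond the range of Theorem~\ref{thm:general}.

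\begin{theorem}\label{thm:planar}
For a regular tessellation, the conclusions of Theorem~\ref{thm:general} hold with $p_u$ in place of $\ptwo$.
\end{theorem}

\begin{note}
For other graphs nothing is claimed about the interval $[\ptwo,p_u)$. To treat the two theorems together, we write $p_+=p_u$ for a regular tessellation and $p_+=\ptwo$ otherwise.
\end{note}

\subsection{Ancona inequalities for the connection function}
Ancona \cite{Anc} showed that the Green's function of a random walk on a hyperbolic graph is multiplicative along geodesics, up to bounded factors. We shall need the strong, cross-ratio form of this property for $\tau_p$.

\begin{theorem}\label{thm:ancona}
For every compact interval $I\subset(0,p_+)$ there are $C<\infty$ and $\varrho<1$ such that for all $p\in I$ and all vertices with $d(u,u')\le1$ and $d(v,v')\le 1$,
\begin{equation}\label{eq:ancona}
\big|\tau_p(u,v)\tau_p(u',v')-\tau_p(u,v')\tau_p(u',v)\big|\le C\varrho^{d(u,v)}\tau_p(u,v)^2 .
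\end{equation}
\end{theorem}

This is proved in section~\ref{sec:ancona} by exchanging halves of two independent configurations at a common regeneration point. Such points are familiar from the Ornstein--Zernike theory of Campanino and Ioffe \cite{CI}. Two further devices come from the study of Green's functions at the spectral radius by Lalley \cite{L3} and Gou\"ezel \cite{Gou}: a doubly exponential bound for detours around a ball, and the passage from an Ancona inequality to a H\"older potential on the automaton of the group.

Inequality \eqref{eq:ancona} concerns real $p$. At complex parameters we prove directly only a crude exponential upper bound for $\tau$ (section~\ref{sec:apriori}). Interpolation between the two estimates shows, in section~\ref{sec:thermo}, that the potential depends analytically on $p$. The dimension formula is proved in section~\ref{sec:dimension}.

\subsection{Critical exponent at the uniqueness threshold}
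For symmetric branching random walk on a hyperbolic group, the dimension of the limit set has a square-root singularity at the recurrence threshold \cite{SWX}. For percolation on a regular tree it approaches its maximum linearly as $p\uparrow p_u=1$. Planar tessellations follow neither law.

\begin{theorem}\label{thm:exponent}
For a regular tessellation, $1-\delta(p)\asymp(p_u-p)^2$ as $p\uparrow p_u$.
\end{theorem}

The proof occupies section~\ref{sec:exponent}.

\subsection{Standing conventions}
Positive constants $c,C$ may differ from one occurrence to the next, and $f\asymp g$ means $cg\le f\le Cg$. The graph $G$ has degree $\Delta$, distance $d$, closed balls $B(x,r)$ and Gromov product
\[
(u|v)_x=\tfrac12\big(d(u,x)+d(v,x)-d(u,v)\big).
\]
The cluster of $v$ is $K_v$, and $\theta(p)=P_p\{|K_o|=\infty\}$. Matrix norms are operator norms on $\ell^2$. For the FKG and BK inequalities see \cite{Gri}.

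\section{Connection function: preliminaries}

\subsection{Long paths}
The FKG inequality gives the Harnack inequalities
\begin{equation}\label{eq:harnack}
\tau_p(u,v')\ge p^{d(v,v')}\tau_p(u,v),\qquad \tau_p(u,v)\ge p^{d(u,v)} .
\end{equation}
Let $T_p^{\ge \ell}(u,v)$ be the probability that some simple open path from $u$ to $v$ has at least $\ell$ edges. The following estimate is essentially from \cite{H2}.

\begin{lemma}\label{lem:long}
If $p_1<\ptwo$, then $\|T_p^{\ge\ell}\|\le Ce^{-c\ell}$ uniformly in $p\le p_1$. Consequently $\tau_p(u,v)$ and $T_p^2(u,v)$ are at most $Ce^{-cd(u,v)}$.
\end{lemma}

\begin{proof}
Any $k$ vertices of a simple path cut it into $k+1$ edge-disjoint pieces. By the BK inequality, $\binom{\ell}{k}T_p^{\ge\ell}\le T_p^{k+1}$ entrywise. With $M=\|T_{p_1}\|$ and $k=\lfloor \ell/(eM)\rfloor$ this gives $\|T_p^{\ge \ell}\|\le Me^{-k}$. If $\ell=\lceil d(u,v)/2\rceil$, then
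\[
\tau_p(u,v)\le T_p^2(u,v)\le (T_p^{\ge\ell}T_p+T_pT_p^{\ge\ell})(u,v),
\]
which proves the second assertion.
\end{proof}

\subsection{Detours}

\begin{lemma}\label{lem:detour}
Fix $p_1<\ptwo$ and $b\ge0$. For $p\le p_1$, $x\in V$ and $r\ge0$, the probability that some open path avoids $B(x,r)$ and has endpoints $u,v$ with $(u|v)_x\le b$ is at most $C\exp(-ce^{cr})$.
\end{lemma}

\begin{proof}
We may take the path $v_0,\dots,v_\ell$ to be simple. The chain inequality used to construct visual metrics \cite[ch.~7]{GH} states that for some $\epsilon>0$ depending only on $G$,
\[
e^{-\epsilon(v_0|v_\ell)_x}\le C\sum_i e^{-\epsilon(v_i|v_{i+1})_x}.
\]
Hence $\sum_i e^{-\epsilon d(x,v_i)}\ge c$. It follows that for some integer $t>r$ the path has at least $ce^{\epsilon t/2}$ vertices at distance exactly $t$ from $x$. The first and last of these are joined by a simple open path with at least $ce^{\epsilon t/2}-1$ edges. By Lemma~\ref{lem:long}, the probability is at most $\sum_{t>r}C\Delta^{2t}\exp(-ce^{\epsilon t/2})$.
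\end{proof}

\subsection{Position along a geodesic}\label{ssec:position}
Given a geodesic $x_0,\dots,x_n$ of $G$, put $\pi(y)=(y|x_n)_{x_0}$. This function changes by at most $1$ across an edge, and
\begin{equation}\label{eq:pi}
\pi(x_i)=i,\qquad \pi(y)-i=(x_n|y)_{x_i}-(x_0|y)_{x_i}.
\end{equation}
In a tree, $\pi(y)$ is the index of the point of the geodesic nearest to $y$. Approximation of five-point sets by trees \cite[ch.~2]{GH} therefore gives an integer $D\ge1$, depending only on $G$, with the following properties.
\begin{enumerate}
\item[(G1)] Every geodesic from $y$ to $x_{\lfloor\pi(y)\rfloor}$ lies in $\{|\pi-\pi(y)|\le D\}$.
\item[(G2)] If $\pi(y)\le i\le\pi(y')$ and $\pi(y')-\pi(y)\ge D$, then $(y|y')_{x_i}\le D$.
\end{enumerate}

\subsection{Duality and barriers}
In this subsection $G$ is a regular tessellation. So is its dual $G^*$. A dual edge is open when the edge it crosses is closed. The dual of a set $L$ of edges is denoted $L^*$. Because the plane is simply connected, $L$ is the edge boundary of a set of vertices if and only if $L^*$ is \emph{even}, that is, has even degree at every dual vertex. We shall use the facts that
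\begin{equation}\label{eq:dual}
p_u(G)=1-p_c(G^*),\qquad \theta_H(q)\asymp q-p_c(H)\quad\text{as } q\downarrow p_c(H),
\end{equation}
for $H=G$ and $H=G^*$; see \cite{BS} and \cite{H1}, respectively.

\begin{lemma}\label{lem:halfplane}
Let $H$ be $G$ or $G^*$, and let $p_1<\ptwo(H)$. There is $R<\infty$ such that, if a half-plane $\mathsf H$ contains the hyperbolic $R$-ball about a vertex $f$ of $H$, then for percolation on $H$ with parameter $q\le p_1$,
\[
P_q\{K_f\text{ is infinite and contained in }\mathsf H\}\ge\theta_H(q)/2 .
\]
\end{lemma}

\begin{proof}
If $K_f$ is infinite and leaves $\mathsf H$, it contains a vertex $z$ within one edge length of the line $\partial\mathsf H$. For some $w$ the events $f\lr w$, $w\lr z$ and $w\lr\infty$ then occur disjointly. This has probability at most $\theta_H(q)\sum_zT_q^2(f,z)$. Only $O(t)$ such vertices $z$ lie within distance $t$ of $f$. By Lemma~\ref{lem:long}, the sum is at most $1/2$ when $R$ is large.
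\end{proof}

\begin{lemma}\label{lem:barrier}
Let $H$ be $G$ or $G^*$, and let $p_c(H)<p_1<\ptwo(H)$. There is an integer $A_1$ with the following property. For every geodesic $x_0,\dots,x_n$ of $G$ and every integer $i\in[A_1,n-A_1]$, there is an increasing event $\mathcal B_i$ for percolation on $H$ such that:
\begin{enumerate}
\item[(a)] $\mathcal B_i$ is determined by the edges of $G$ with both ends in $\{|\pi-i|<A_1\}$;
\item[(b)] on $\mathcal B_i$ these edges, or their duals if $H=G^*$, contain a connected open set that separates $\{\pi\le i-A_1\}$ from $\{\pi\ge i+A_1\}$ in the plane, and that contains $x_i$ if $H=G$;
\item[(c)] $P_q(\mathcal B_i)\ge c\,\theta_H(q)^2$ for $p_c(H)\le q\le p_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place $x_i$ at the center of the Poincar\'e disk. Gromov products at $x_i$ in $G$ and in $\HH^2$ agree up to multiplicative and additive constants. Thus $(y|y')_{x_i}$ is large exactly when $y,y'$ are close to each other and to the unit circle in the Euclidean metric. Since $(x_0|x_n)_{x_i}=0$, for large $A_1$ the points $x_0,x_n$ are close to points $\xi,\xi'$ of the circle whose distance is bounded below.

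Choose disjoint half-planes $\mathsf H_1,\mathsf H_2$, of a fixed small Euclidean size, at the midpoints of the two arcs between $\xi$ and $\xi'$. Choose vertices $f_k\in\mathsf H_k$ as in Lemma~\ref{lem:halfplane}, at bounded distance from $x_i$. Join them by a path $\beta$ of $H$ of bounded length, passing through $x_i$ if $H=G$. None of these bounds depends on $A_1$. Let $\mathcal B_i$ be the event that $\beta$ is open and that each $f_k$ starts an infinite simple open path in $\mathsf H_k$. Then (c) follows from Lemma~\ref{lem:halfplane} and FKG.

At the ends of edges that meet $\mathsf H_1\cup\beta\cup\mathsf H_2$, both Gromov products in \eqref{eq:pi} are bounded. This gives (a) for large $A_1$. Also by \eqref{eq:pi}, for large $A_1$ the sets $\{\pi\le i-A_1\}$ and $\{\pi\ge i+A_1\}$ lie in Euclidean neighborhoods of $\xi$ and $\xi'$ that miss $\mathsf H_1\cup\beta\cup\mathsf H_2$. The union of $\beta$ and the two infinite paths runs from one arc to the other, so it separates these neighborhoods.
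\end{proof}

\section{A priori estimates at complex parameters}\label{sec:apriori}

\begin{proposition}\label{prop:apriori}
Every $p_*\in(0,p_+)$ is the center of a complex disk to which all the functions $p\mapsto\tau_p(u,v)$ extend holomorphically, with $|\tau_z(u,v)|\le C^{1+d(u,v)}$.
\end{proposition}

\subsection{Blocks}
A \emph{block} of a configuration is a component of the open subgraph after its bridges have been deleted. Two vertices lie in the same block exactly when they are joined by two edge-disjoint open paths. The blocks and bridges of a cluster form a tree. Let $\mathfrak B$ be the vertex set of the block of $o$. The next proof is a variant of the tree-graph method of Aizenman and Newman \cite{AN}.

\begin{lemma}\label{lem:block}
If $p_1<\ptwo$, then $E_p\,e^{c|\mathfrak B|}\le C$ uniformly in $p\le p_1$.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_n\in\mathfrak B$, and start with the graph $H_0=\{o\}$. Given $H_{i-1}$, take two edge-disjoint open paths from $y_i$ to $o$, and stop each at its first vertex in $H_{i-1}$. Together they form a trail $\gamma_i$, possibly trivial, which passes through $y_i$ and has no edge in $H_{i-1}$. Put $H_i=H_{i-1}\cup\gamma_i$.

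Mark $y_i$ on $\gamma_i$. For each end of $\gamma_i$ other than $o$, mark an occurrence of that vertex on an earlier trail. If $\gamma_i$ carries $k_i$ marks, counted with multiplicity, then $\sum k_i\le3n$. There are at most $C^n$ choices for the numbers $k_i$ and for the rank of each $y_i$ among the marks on $\gamma_i$.

Fix these choices. The marks cut the trails into edge-disjoint pieces, so the BK inequality applies. Sum over the locations of the marks and ends, beginning with $\gamma_n$ and working backwards. The ends of $\gamma_i$ range over the set $Y$ consisting of $o$ and the marks on earlier trails. With $M=\|T_{p_1}\|$, the sum belonging to $\gamma_i$ is therefore at most
\[
\langle \mathbf 1_Y,T_p^{k_i+1}\mathbf 1_Y\rangle\le(3n+1)M^{k_i+1}.
\]
Hence $E_p|\mathfrak B|^n\le C^n(3n+1)^nM^{4n}$ for every $n$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori} for $p_*<\ptwo$}
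Let $q$ range over a compact neighborhood of $p_*$ in $(0,\ptwo)$, and let $f$ be the indicator of $\{u\lr v\}$. For a finite set $F$ of edges put
\[
\nabla_Ff(\omega)=\sum_{F'\subset F}(-1)^{|F\setminus F'|}f(\omega\cup F').
\]
Percolation with parameter $q+b(1-q)$ is the union of independent percolations with parameters $q$ and $b$. Restrict the second to a finite set of edges, and let this set increase to $E$. This gives
\begin{equation}\label{eq:series}
\tau_{q+b(1-q)}(u,v)=\sum_F b^{|F|}E_q\nabla_Ff
\end{equation}
for every $b\in[0,1]$ at which the series converges absolutely.

Let $\mathcal A_F$ be the event that $u\lr v$ and that each edge of $F$ lies on a simple open path from $u$ to $v$. If $\nabla_Ff(\omega)\ne0$, then each edge of $F$ is pivotal in some $\omega\cup F'$, so $\omega\cup F\in\mathcal A_F$. For complex $b$ the series is thus dominated by $\sum_F\kappa^{|F|}P_q(\mathcal A_F)$, where $\kappa=2|b|/q$.

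Define a symmetric matrix
\[
N(w,w')=\kappa\,\mathbf 1\{w\sim w'\}+\sum_{F\neq\emptyset}\kappa^{|F|}P_q\{w,\ w'\text{ and }F\text{ lie in one block}\}.
\]
Its row sums are at most $\kappa\Delta+E_q[|\mathfrak B|((1+\kappa)^{\Delta|\mathfrak B|}-1)]$. By Lemma~\ref{lem:block}, $\|N\|\le C\kappa$ for small $\kappa$.

On $\mathcal A_F$, each edge of $F$ is a bridge, or lies in a block, on the route from $u$ to $v$ in the tree of blocks. List in order the bridges and blocks that contain an edge of $F$, with the vertices at which the route enters and leaves them. These items are linked by open paths that are edge-disjoint from each other and from the items. The BK inequality gives
\[
\sum_F\kappa^{|F|}P_q(\mathcal A_F)\le\sum_{k\ge0}\big(T_q(NT_q)^k\big)(u,v)\le2\|T_q\|
\]
for $|b|\le b_0$, where $b_0>0$ does not depend on $q,u,v$. Now use \eqref{eq:series} with $q$ slightly smaller than $p_*$. \qed

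\subsection{Proof of Proposition~\ref{prop:apriori} for regular tessellations}
Hermon and Hutchcroft \cite{HH} proved that on a nonamenable transitive graph, at every parameter above $p_c$, the probability $P\{k\le|K_o|<\infty\}$ decays exponentially in $k$. By \eqref{eq:dual} this applies to the dual configuration when $p_*<p_u$. We pass from this tail bound to analyticity as in \cite{Kes,GP}.

Let $L$ be the edge set of a geodesic of length $n\ge1$ from $u$ to $v$. Let $F$ be the set of dual vertices whose tiles touch this geodesic. It is connected, and $|F|\le Cn$. For $f\in F$ let $K'_f$ be the open dual cluster of $f$ in $G^*\setminus L^*$.

The vertices $u,v$ are disconnected if and only if some even set of open dual edges has an odd number of edges in $L^*$. A set of open edges of $L^*$ can be completed to an even set, by open edges outside $L^*$, if and only if each \emph{finite} $K_f'$ contains an even number of its odd-degree vertices. Hence the event $\{u\lr v\}$ is determined by the states of the edges of $L$, the set $S$ of those $f$ for which $K'_f$ is finite, and the clusters $K'_f$, $f\in S$. Moreover,
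\[
\mathbf 1\{S=S_0\}=\sum_{S_0\subset S_1\subset F}(-1)^{|S_1\setminus S_0|}\mathbf 1\{S\supset S_1\}.
\]
So $\tau_p(u,v)$ is a signed sum of at most $3^{|F|}$ series, one for each pair $(S_0,S_1)$. The terms of each series are the probabilities of disjoint cylinder events. Such an event specifies the states on $L$ and the finite clusters $K_f'$, $f\in S_1$. It involves at most $n+C|K'|$ edges, where $K'=\bigcup_{f\in S_1}K_f'$.

Given $\epsilon>0$, replacing $p_*$ by a sufficiently close complex $z$ multiplies the modulus of a cylinder probability by at most $e^{\epsilon}$ per edge. It therefore suffices to prove that, for some $c>0$,
\begin{equation}\label{eq:joint}
E_{p_*}\big[e^{c|K'|};\ |K'|<\infty\big]\le C^n .
\end{equation}
Open a fixed dual spanning tree of $F$, and close every other dual edge that lies in $L^*$ or has an end in $F\setminus K'$. This makes $K'\cup F$ a single finite dual cluster. Only edges touching $F$ have been changed, and there are at most $Cn$ of these. Thus \eqref{eq:joint} follows from the theorem of \cite{HH}. \qed

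\section{The Ancona inequalities}\label{sec:ancona}

Fix a geodesic $u=x_0,\dots,x_n=v$, with $\pi$ as in section~\ref{ssec:position}. By \eqref{eq:harnack} it is enough to prove \eqref{eq:ancona} for large $n$. By \eqref{eq:thresholds} there are two cases: $I\subset(0,\ptwo)$, and $I\subset(p_c,p_u)$ with $G$ a regular tessellation. Constants in this section are uniform for $p\in I$.

\subsection{Gates and switching}
Let $A$ be a positive integer, to be chosen in each case, and let $J$ be the set of multiples of $5A$ in $[2A+2,n-2A-2]$. For $j\in J$ let $E_j^-$ be the set of edges with both ends in $\{\pi\le j\}$, and let $E_j^+=E\setminus E_j^-$. Let $U_j$ be the set of edges with both ends in $\{|\pi-j|\le A\}$. The sets $U_j$ are disjoint.

\begin{definition}
A \emph{gate} at $j$ is an event $R_j=R_j^-\cap R_j^+$, with $R_j^\pm$ determined by the edges of $U_j\cap E_j^\pm$, on which the following holds. Whenever $\pi(y)\le j-A$ and $\pi(y')\ge j+A$,
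\[
y\lr y'\quad\Longleftrightarrow\quad y\lr x_j\text{ in }E_j^-\ \text{ and }\ x_j\lr y'\text{ in }E_j^+ .
\]
\end{definition}

Suppose a gate has been chosen at each $j\in J$. Let $\omega,\omega'$ be independent configurations, with joint law $\mathbf P$. Call $j$ a \emph{common gate} if both lie in $R_j$, and let $\mathcal N$ be the event that there is none. Put
\begin{align*}
\mathcal C_1&=\{u\lr v\text{ in }\omega,\ u'\lr v'\text{ in }\omega'\},\\
\mathcal C_2&=\{u\lr v'\text{ in }\omega,\ u'\lr v\text{ in }\omega'\}.
\end{align*}

Off $\mathcal N$, let $j$ be the first common gate and exchange the restrictions of $\omega$ and $\omega'$ to $E_j^+$. Then $j$ is still the first common gate. The exchange is therefore a measure-preserving involution of $\mathcal N^c$, and it interchanges $\mathcal C_1$ and $\mathcal C_2$. The left side of \eqref{eq:ancona} thus equals $|\mathbf P(\mathcal C_1\cap\mathcal N)-\mathbf P(\mathcal C_2\cap\mathcal N)|$. By \eqref{eq:harnack}, both $\mathbf P(\mathcal C_1)$ and $\mathbf P(\mathcal C_2)$ are comparable to $\tau_p(u,v)^2$. It remains to choose gates so that
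\begin{equation}\label{eq:goal}
\mathbf P(\mathcal C\cap\mathcal N)\le Ce^{-cn}\,\mathbf P(\mathcal C)\qquad\text{for }\mathcal C=\mathcal C_1,\mathcal C_2 .
\end{equation}

\subsection{Open gates in the plane}\label{ssec:open}
Let $G$ be a regular tessellation and $I\subset(p_c,p_u)$. Take $A=2A_1+1$, with $A_1$ from Lemma~\ref{lem:barrier} for $H=G$. Let $R_j^-$ be the event that the open cluster of $x_j$ in $U_j\cap E_j^-$ meets every path of $G$ from $\{\pi\le j-A\}$ to $\{\pi\ge j-1\}$. Let $R_j^+$ be the event that its open cluster in $U_j\cap E_j^+$ meets every path from $\{\pi\ge j+A\}$ to $\{\pi\le j+1\}$.

This is a gate. Indeed, an open path from $y$ to $y'$ uses only edges of $E_j^-$ until it first reaches $\{\pi\ge j-1\}$, and only edges of $E_j^+$ after it last visits $\{\pi\le j+1\}$.

The event $R_j$ occurs if the barriers $\mathcal B_{j-A_1-1}$ and $\mathcal B_{j+A_1+1}$ are present and the geodesic between them is open. By Lemma~\ref{lem:barrier}, FKG and monotonicity in $p$, we have $P_p(R_j)\ge c$. The events $R_j$ are increasing and independent. Since $\mathcal C$ is increasing and $\mathcal N$ is decreasing, FKG gives
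\[
\mathbf P(\mathcal C\cap\mathcal N)\le(1-c^2)^{|J|}\,\mathbf P(\mathcal C),
\]
which is \eqref{eq:goal}.

\subsection{Closed gates below $\ptwo$}
Now let $I\subset(0,\ptwo)$. Take $A=3D+4$, and put
\[
W_j=\{j-1<\pi\le j\},\qquad M_j=\{|\pi-j|\le D+2\}.
\]
Let $R_j^-$ be the event that every open path in $E_j^-$ from $\{\pi\le j-D-1\}$ to $W_j$ contains $x_j$. Let $R_j^+$ be the event that every open path in $E_j^+$ from $\{\pi\ge j+D+1\}$ to $W_j$ contains $x_j$. A path that violates either condition has a violating subpath inside $M_j$, so both events are determined by $U_j$.

A path from $y$ to $y'$ must visit $W_j$. It lies in $E_j^-$ up to its first visit and in $E_j^+$ after its last. If the path is open and $R_j$ holds, both visits are at $x_j$. So $R_j$ is a gate.

Call a path \emph{$r_0$-tight} at $j$ if all its vertices in $\{|\pi-j|\le A\}$ lie in $B(x_j,r_0)$.

\begin{lemma}\label{lem:surgery}
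For every $r_0$ there are $c_0>0$ and events $Q_j\subset R_j$, determined by $U_j$, with $P_p(Q_j)\ge c_0$ and the following property. Let $S\subset J$, and let $\gamma$ be a path from $\{\pi\le1\}$ to $\{\pi\ge n-1\}$ that is $r_0$-tight at every $j\in S$. If the edges of $\gamma$ outside $\bigcup_{j\in S}U_j$ are open, and $Q_j$ holds for all $j\in S$, then the ends of $\gamma$ are connected.
\end{lemma}

\begin{proof}
Take $r\ge2r_0+A$. Define $Q_j$ by four conditions.
\begin{enumerate}
\item[(a)] The edges of the geodesic $x_0,\dots,x_n$ that lie in $U_j$ are open.
\item[(b)] All other edges with both ends in $M_j$ and an end in $B(x_j,r)$ are closed.
\item[(c)] All remaining edges of $U_j$ with an end in $B(x_j,r)$ are open.
\item[(d)] No open path in $M_j\setminus B(x_j,r)$ joins two vertices whose values of $\pi$ differ by $D$ or more.
\end{enumerate}
By (G2), the ends of a path as in (d) have Gromov product at most $2D+2$ at $x_j$. By Lemma~\ref{lem:detour}, (d) has probability at least $1/2$ once $r$ is large. Conditions (a)--(c) concern a bounded number of other edges. Hence $P_p(Q_j)\ge c_0$.

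On $Q_j$, an open path in $M_j$ that meets $B(x_j,r)$ and has an edge runs along the geodesic. It can therefore reach $W_j$ only at $x_j$. With (d), this shows that $Q_j\subset R_j$.

Finally, for $j\in S$ consider the maximal subpaths of $\gamma$ in $\{|\pi-j|\le2D+4\}$. All other edges of $\gamma$ in $U_j$ are open, by tightness, (a) and (c). An end $z$ of such a subpath satisfies $2D+3<|\pi(z)-j|\le2D+4$. By (G1), a geodesic from $z$ to $x_{\lfloor\pi(z)\rfloor}$ lies in $\{|\pi-j|\le A\}\setminus M_j$. It also lies in $B(x_j,r)$, so it is open. By (a), each of these subpaths can be replaced by an open path with the same ends.
\end{proof}

We now prove \eqref{eq:goal}. By \eqref{eq:harnack}, $\mathbf P(\mathcal C)\ge e^{-Cn}$. Let $\mathcal C'\subset\mathcal C$ be the event that both connections are made by simple paths with at most $Mn$ vertices. By Lemma~\ref{lem:long} we can fix $M$ so that, for large $n$,
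\begin{equation}\label{eq:short}
\mathbf P(\mathcal C\setminus\mathcal C')\le e^{-n}\,\mathbf P(\mathcal C).
\end{equation}

The bands $\{|\pi-j|\le2A\}$, $j\in J$, are disjoint, and $|J|\ge n/(6A)$ for large $n$. Put $\ell=24AM$. A path with at most $Mn$ vertices has more than $\ell$ vertices in at most $|J|/4$ of the bands. Suppose it has at most $\ell$ in the band of $j$, and let $z$ be one of its vertices with $|\pi(z)-j|\le A$. Within $\ell$ steps the path reaches a vertex $z'$ with $|\pi(z')-\pi(z)|>A$. By (G2),
\[
d(z,x_j)\le r_0:=\ell+2D+A+1 .
\]
So on $\mathcal C'$ there are at least $|J|/2$ indices at which both paths are $r_0$-tight. Apply Lemma~\ref{lem:surgery} with this $r_0$.

For $S\subset J$ let $\mathcal G_S$ be the following event. No $j\in J\setminus S$ is a common gate, and in each of $\omega,\omega'$ the pair of vertices specified by $\mathcal C$ is joined by a path that is $r_0$-tight at all $j\in S$ and open outside $\bigcup_{j\in S}U_j$. This event is independent of the edges in $\bigcup_{j\in S}U_j$. If it occurs, and both configurations lie in $Q_j$ for all $j\in S$, then $\mathcal C$ occurs and the set of common gates is exactly $S$. Summing over $S$,
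\[
\mathbf P(\mathcal C)\ge\sum_{S\subset J}c_0^{2|S|}\,\mathbf P(\mathcal G_S)\ge(1+c_0^2)^{|J|/2}\,\mathbf P(\mathcal C'\cap\mathcal N).
\]
The second inequality holds because, on $\mathcal C'\cap\mathcal N$, the event $\mathcal G_S$ occurs for every set $S$ of indices at which both paths are tight. With \eqref{eq:short} this proves \eqref{eq:goal}, and hence Theorem~\ref{thm:ancona}. \qed

\section{Thermodynamic formalism}\label{sec:thermo}

\subsection{An analytic family of interactions}
Generate $\Gamma$ by the elements $g\ne1$ with $d(o,go)\le1$. The word length of $g$ then equals $d(o,go)$ whenever $go\neq o$. For a word $w$ in the generators put $t_z(w)=\tau_z(o,wo)$. If $w$ has length at least $2$, write $w^-$, ${}^-w$ and $w^\circ$ for the words obtained by deleting its last letter, its first letter, and both. Define
\[
\Phi_z(w)=\log\frac{t_z(w)\,t_z(w^\circ)}{t_z(w^-)\,t_z({}^-w)},
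\]
and put $\Phi_z(s)=\log t_z(s)$ for a single letter $s$. Whenever these logarithms exist, telescoping gives
\begin{equation}\label{eq:telescope}
t_z(s_1\cdots s_n)=\exp\sum_{1\le i\le j\le n}\Phi_z(s_i\cdots s_j).
\end{equation}

\begin{proposition}\label{prop:interaction}
Every $p_*\in(0,p_+)$ has a complex neighborhood on which $\Phi_z(w)$ is holomorphic for all geodesic words $w$, is real for real $z$, and satisfies $|\Phi_z(w)|\le Ce^{-cn}$, where $n$ is the length of $w$.
\end{proposition}

\begin{proof}
Write $t_*=t_{p_*}$ and
\[
Y_z(w)=t_z(w)t_z(w^\circ)-t_z(w^-)t_z({}^-w).
\]
By Proposition~\ref{prop:apriori}, $|Y_z(w)|\le C^n$ on a disk $|z-p_*|\le h$. By Theorem~\ref{thm:ancona} and monotonicity, $|Y_p(w)|\le C\varrho^nt_*(w)^2$ for $p\in[p_*-h,p_*]$.

Slit the disk along this radius, and let $\kappa(z)$ be the harmonic measure of the circle in the slit disk. Then $\kappa(z)\to0$ as $z\to p_*$. Since $\log|Y_z(w)|$ is subharmonic,
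\[
|Y_z(w)|\le\big(C\varrho^nt_*(w)^2\big)^{1-\kappa(z)}C^{n\kappa(z)} .
\]
Now $t_*(w)\ge p_*^n$. Hence on a smaller disk, independent of $w$,
\begin{equation}\label{eq:Y}
|Y_z(w)|\le C\varrho^{n/2}\,t_*(w^-)\,t_*({}^-w),
\end{equation}
where we have also used \eqref{eq:harnack}.

Choose $\eta>0$ such that $\lambda:=\varrho^{1/2}e^{2\eta}<1$. With $C$ as in \eqref{eq:Y}, choose $N\ge1$ such that $C\lambda^N\le1/2$ and $\sum_{n>N}4C\lambda^n\le\eta/2$. Put $\epsilon_n=\eta/(2N)$ for $n\le N$ and $\epsilon_n=4C\lambda^n$ for $n>N$. We claim that, on a suitable disk, $\Phi_z(w)$ is holomorphic and
\[
|\Phi_z(w)-\Phi_{p_*}(w)|\le\epsilon_n .
\]
For the finitely many words of length at most $N$ this is arranged by shrinking the disk once.

Let $n>N$, and assume the claim for shorter words. Since $\sum\epsilon_k\le\eta$, equation \eqref{eq:telescope} gives $|t_z(w')|\ge e^{-\eta n}t_*(w')$ for $w'=w^-$ and $w'={}^-w$. By \eqref{eq:Y},
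\[
\left|\frac{Y_z(w)}{t_z(w^-)t_z({}^-w)}\right|\le C\lambda^n\le\frac12 .
\]
The function $\Phi_z(w)$ is the principal logarithm of $1$ plus this ratio. It is holomorphic and has modulus at most $2C\lambda^n$, at $z=p_*$ as well as elsewhere in the disk. This completes the induction and proves the proposition.
\end{proof}

\subsection{Automatic structure}
By Cannon's theorem \cite[ch.~9]{GH}, there is a finite directed graph, with edges labeled by generators and with an initial state, such that the paths from the initial state spell geodesic words and represent each element of $\Gamma$ exactly once. We may assume that every state is accessible. Then all paths spell geodesic words, and distinct paths from a given state represent distinct elements.

There is a strongly connected component $\mathcal A$ of this graph, and a finite set $B\subset\Gamma$, such that every element of $\Gamma$ has the form $bwb'$, with $b,b'\in B$ and $w$ spelled by a path in $\mathcal A$. Any component of maximal growth has this property, by the growth theorem of Arzhantseva and Lysenok \cite{AL}; see \cite[sec.~4]{GMM}. In view of \eqref{eq:harnack}, the series in \eqref{eq:delta} converges if and only if
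\begin{equation}\label{eq:component}
\sum_{w\text{ a path in }\mathcal A}t_p(w)\,e^{-s|w|_X}<\infty .
\end{equation}

Let $\Sigma$ be the shift space of one-sided infinite paths in $\mathcal A$. For $\alpha\in\Sigma$ with labels $s_1,s_2,\dots$ define
\[
\varphi_z(\alpha)=\sum_{n\ge1}\Phi_z(s_1\cdots s_n).
\]
By Proposition~\ref{prop:interaction}, $z\mapsto\varphi_z$ is holomorphic near $p_*$, with values in a space of H\"older functions on $\Sigma$. By \eqref{eq:telescope}, for real $p$ its Birkhoff sums satisfy
\begin{equation}\label{eq:birkhoff}
S_n\varphi_p(\alpha)=\log t_p(s_1\cdots s_n)+O(1).
\end{equation}

There is likewise a H\"older function $\psi$ with $S_n\psi(\alpha)=|s_1\cdots s_n|_X+O(1)$. If $X=G$, take $\psi=1$. If $X$ is CAT$(-1)$, apply the preceding construction to the second differences
\[
\Psi(w)=|w|_X+|w^\circ|_X-|w^-|_X-|{}^-w|_X=2\big[(s_1|w)-(s_1|w^-)\big],
\]
where the Gromov products are those of orbit points in $X$, based at $o_X$. In a CAT$(-1)$ space $e^{-(\cdot|\cdot)}$ obeys the triangle inequality \cite{NS}. The two products above are bounded, while $(w|w^-)\ge cn-C$. Hence $|\Psi(w)|\le Ce^{-cn}$, as the construction requires.

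\subsection{Analyticity of $\delta$}

\begin{proposition}\label{prop:analytic}
The function $\delta$ is real-analytic on $(0,p_+)$, with $\delta'>0$ and $\delta(p_c)=0$.
\end{proposition}

\begin{proof}
On an irreducible subshift of finite type the pressure is a real-analytic function of a H\"older potential, and its derivative is integration against the equilibrium state \cite{PP}. Since $S_n\psi\ge cn-C$, the function
\[
(p,s)\mapsto\Press(\varphi_p-s\psi)
\]
has $s$-derivative at most $-c$. By \eqref{eq:birkhoff}, the series \eqref{eq:component} converges when this pressure is negative and diverges when it is positive. So $\delta(p)$ is its unique zero, and the implicit function theorem gives analyticity.

For $p<p_+$ we have $t_p(g)\le Ce^{-c|g|_X}$. This follows from Lemma~\ref{lem:long} or, for a regular tessellation, from Proposition~\ref{prop:rate} below and monotonicity. Also $t_{p^\gamma}(g)\le t_p(g)^\gamma$ for $\gamma\ge1$, by \cite[Theorem~2.38]{Gri}. Therefore $\delta(p^\gamma)\le\delta(p)-c(\gamma-1)$. Letting $\gamma\downarrow1$ gives $\delta'(p)>0$.

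Finally, $\sum_v\tau_p(o,v)$ is finite for $p<p_c$ (see \cite{DT}) and infinite for $p>p_c$. Thus $\delta\le0$ below $p_c$ and $\delta\ge0$ above it. Since $p_c<p_+$, continuity gives $\delta(p_c)=0$.
\end{proof}

\section{Evaluation of the dimension}\label{sec:dimension}

Fix $p\in(p_c,p_+)$, so that $\delta(p)>0$. Lyons and Schramm \cite{LS} proved that, for a transitive unimodular group of automorphisms, no invariant measurable property distinguishes between the infinite clusters of Bernoulli percolation. The group $\Gamma$ acts on its boundary by bi-Lipschitz maps. Hence, by ergodicity, $\dim_H\Lambda(K)$ is almost surely the same constant for all infinite clusters. To finish the proofs of Theorems~\ref{thm:general} and~\ref{thm:planar} we identify this constant.

\subsection{The upper bound}
Choose an integer $b$ such that, whenever a geodesic ray from $o$ to $\xi$ passes through $x$, all vertices close enough to $\xi$ lie in $\mathrm{Cone}(x)=\{y:(o|y)_x\le b\}$. We claim that for large $n=d(o,x)$,
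\begin{equation}\label{eq:cone}
P_p\{K_o\cap\mathrm{Cone}(x)\neq\emptyset\}\le C^{\sqrt n}\,\tau_p(o,x).
\end{equation}
If $p<\ptwo$, Lemma~\ref{lem:detour} bounds the left side by
\[
C\exp(-ce^{c\sqrt n})+\sum_{z\in B(x,\sqrt n)}\tau_p(o,z),
\]
and \eqref{eq:harnack} gives the claim.

For a regular tessellation, take a geodesic from $x_0=o$ to $x_n=x$. Then $\mathrm{Cone}(x)=\{\pi\ge n-b\}$. Put $i=n-b-A_1$. If $K_o$ meets the cone and the open barrier $\mathcal B_i$ of Lemma~\ref{lem:barrier} is present, then $o\lr x_i$. By FKG the left side of \eqref{eq:cone} is at most $C\tau_p(o,x_i)\le C\tau_p(o,x)$.

Write $x=g_xo$. The ends of the rays from $o$ through $x$ form a set of diameter at most $Ce^{-a|g_x|_X}$. These sets, for those $x$ at distance $n$ whose cones meet $K_o$, cover $\Lambda(K_o)$. For $s>\delta(p)$, the expected sum of their diameters to the power $s/a$ is at most
\[
C^{\sqrt n}\sum_{d(o,x)=n}\tau_p(o,x)e^{-s|g_x|_X},
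\]
which tends to zero exponentially fast. So $\dim_H\Lambda(K_o)\le\delta(p)/a$ almost surely.

\subsection{The lower bound}
We use the second-moment method for dependent percolation on a tree, as in Lyons \cite{Ly}. Let $0<s<\delta(p)$, and fix a state of $\mathcal A$. The pressure of $\varphi_p-s\psi$ is positive, and every path in $\mathcal A$ extends by boundedly many steps to a loop at this state. Hence the sums of $t_p(w)e^{-s|w|_X}$ over loops of length $N$ are unbounded in $N$.

Passing to a family of loops whose group elements are pairwise at distance at least $b_0$ costs only a factor depending on $b_0$. Take $b_0$ large compared with the hyperbolicity constant. We obtain such a family $F$, of loops of a common length $N$, and a radius $R\ge N$, for which
\[
Z:=\sum_{w\in F}t^R(w)e^{-s|w|_X}>1,\qquad t^R(w)=P_p\{o\lr wo\text{ in }B(o,R)\}.
\]
Concatenations of loops in $F$ are geodesic words. By the choice of $b_0$, two concatenations that begin with different loops have Gromov product at most $N$. Hence the tree $\bigcup_kF^k$ embeds quasi-isometrically in $G$, and $F^{\mathbb N}$ embeds in $\partial\Gamma$. Two points of $F^{\mathbb N}$ whose longest common prefix is $\mathbf u$ are at visual distance at least $ce^{-a|\mathbf u|_X}$.

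For $\mathbf w=(w_1,\dots,w_k)\in F^k$ put $g_i=w_1\cdots w_i$. Let $\mathcal E_{\mathbf w}$ be the event that $g_{i-1}o\lr g_io$ in $B(g_{i-1}o,R)$ for every $i\le k$. By FKG, $P_p(\mathcal E_{\mathbf w})\ge\prod_i t^R(w_i)$.

Let $\mathbf w,\mathbf w'$ have longest common prefix $\mathbf u$. Omit a bounded number of steps just after $\mathbf u$ on each branch. The prefix and the two remaining tails then involve disjoint sets of edges. Independence, followed by FKG to restore the omitted steps, gives
\begin{equation}\label{eq:quasi}
P_p(\mathcal E_{\mathbf w}\cap\mathcal E_{\mathbf w'})\le C\,P_p(\mathcal E_{\mathbf w})P_p(\mathcal E_{\mathbf w'})/P_p(\mathcal E_{\mathbf u}).
\end{equation}

Let $\nu$ be the product measure on $F^{\mathbb N}$ with weights $t^R(w)e^{-s|w|_X}/Z$. It has no atoms, because $Z>1$ forces $|F|\ge2$. Let $\mu_k$ have density $\mathbf 1_{\mathcal E_{\mathbf w}}/P_p(\mathcal E_{\mathbf w})$ with respect to $\nu$ on each cylinder $[\mathbf w]$, $\mathbf w\in F^k$. Its expected mass is $1$. By \eqref{eq:quasi} and the inequality $|\mathbf u|_X\le\sum|u_i|_X$, its expected $(s/a)$-energy is at most
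\[
C\sum_{m\ge0}\sum_{\mathbf u\in F^m}\nu[\mathbf u]^2\prod_{i=1}^m\frac{e^{s|u_i|_X}}{t^R(u_i)}=C\sum_{m\ge0}Z^{-m}<\infty .
\]
This also bounds the second moment of the mass. By the Paley--Zygmund and Markov inequalities, with positive probability a subsequence of the $\mu_k$ has masses bounded below and energies bounded above. A weak limit is then a nonzero measure of finite $(s/a)$-energy carried by $\Lambda(K_o)$. Thus $\dim_H\Lambda(K_o)\ge s/a$ with positive probability. Letting $s\uparrow\delta(p)$ proves \eqref{eq:dimension}. \qed

\section{Critical exponent at the uniqueness threshold}\label{sec:exponent}

Let $G$ be a regular tessellation. The proof of the following estimate uses nothing from sections~\ref{sec:apriori}--\ref{sec:dimension}.

\begin{proposition}\label{prop:rate}
For all sufficiently small $\epsilon=p_u-p>0$ and all $u,v\in V$,
\[
c\,e^{-C\epsilon^2d(u,v)}\le\tau_p(u,v)\le C\,e^{-c\epsilon^2d(u,v)},
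\]
with constants independent of $\epsilon$.
\end{proposition}

\begin{proof}
Fix a geodesic $u=x_0,\dots,x_n=v$, and put $\theta^*=\theta_{G^*}(1-p)$. By \eqref{eq:dual}, $\theta^*\asymp\epsilon$.

Apply Lemma~\ref{lem:barrier} with $H=G^*$ at the multiples $i$ of $2A_1$ in $[A_1,n-A_1]$. The events $\mathcal B_i$ are independent, each has probability at least $c\epsilon^2$, and each prevents a connection from $u$ to $v$. This gives the upper bound.

For the lower bound, suppose that $K_u$ and $K_v$ are infinite and distinct. The edge boundary of the component of $v$ in $G\setminus K_u$ is a minimal cut, and it is infinite because $G$ has one end. Its dual is a minimal nonempty even set, and hence a bi-infinite simple path. This path is open and crosses an edge of the geodesic.

For each edge $e$ of the geodesic, let $\mathcal D_e$ be the event that $e^*$ lies on no bi-infinite simple open dual path. It is increasing, and by BK its probability is at least $1-(\theta^*)^2$. We have just seen that $u\lr v$ if both clusters are infinite and all the $\mathcal D_e$ occur. By FKG,
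\[
\tau_p(u,v)\ge\theta(p)^2\big(1-(\theta^*)^2\big)^n .
\]
Since $p_u>p_c$, the factor $\theta(p)^2$ is bounded below for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
The series $\sum_ge^{-s|g|_X}$ has exponent of convergence $1$, because $\Gamma$ is cocompact in $\HH^2$. The distances $|g|_X$ and $d(o,go)$ agree up to multiplicative and additive constants. Inserting Proposition~\ref{prop:rate} in \eqref{eq:delta} gives $1-C\epsilon^2\le\delta(p)\le1-c\epsilon^2$.
\end{proof}

\end{document}
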